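\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=0.9in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\sT}{\mathsf T}
\newcommand{\ALE}{\mathrm{ALE}_\beta}
\newcommand{\eps}{\epsilon}
\newcommand{\ri}{\mathrm i}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\title{A Lindeberg criterion for dynamical edge universality\\ and the Airy$_\beta$ line ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $\beta>0$ we give a necessary and sufficient condition for edge convergence to the Airy$_\beta$ line ensemble in three particle systems: Dyson Brownian motion with a $C^6$ potential, the $\beta$-corners process, and Jack--Bernoulli walks. The initial configuration and the observation time may depend arbitrarily on the number of particles. The condition asks that one explicit ratio of Lindeberg type tend to zero. No limit shape, rate of convergence or edge regularity is assumed. As a consequence, Dyson Brownian motion relaxes at the edge as soon as $T\gg n^{-1/3}$, under a lower bound on the initial mass, and this is optimal.

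The proof follows a single real characteristic, along which four Taylor coefficients of the Stieltjes transform are almost conserved. These four numbers suffice to verify the pole-evolution characterization of Huang and Zhang.
\end{abstract}

\section{Introduction}

\subsection{Background and the Airy$_\beta$ line ensemble}

The Airy$_\beta$ line ensemble $\ALE=(\mathcal A_i^\beta)_{i\ge1}$ is the stationary process seen at the edge of Gaussian Dyson Brownian motion. For $\beta=2$ it goes back to \cite{PS,CH}. It was constructed for $\beta\ge1$ in \cite{Lan} and for all $\beta>0$ in \cite{GXZ,HZ}.

Huang, Xu and Xu \cite[Theorem 5.1]{HXX} recently proved that it attracts three families of systems out of equilibrium. Their theorem concerns a fixed macroscopic time, analytic model data, and a limit shape with a square-root edge. The initial data must have no outliers, and their Stieltjes transform must be within $O(1/n)$ of its limit.

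Here we determine exactly which initial data and which times lead to $\ALE$. The answer resembles Lindeberg's condition for the central limit theorem. Each initial particle contributes to the cube of the fluctuation scale, and $\ALE$ appears precisely when no single contribution is comparable to the total.

\subsection{The models}

Fix $\beta>0$ and put $\theta=\beta/2$. Each system $\lambda_1(s)\ge\lambda_2(s)\ge\cdots$ starts from a deterministic configuration $a_1\ge\dots\ge a_n$ and is observed near a time $T>0$. Both may depend on $n\to\infty$. To each system we attach a deterministic edge $E_s$, a threshold $u>a_1$, scales $\chi$ and $\zeta$ for space and time, and a \emph{Lindeberg ratio} $\cL$.

\paragraph{Dyson Brownian motion (DBM).}
Fix $R,T_0>0$ and $V\in C^6(\R)$ with $V''$ bounded below, and put $b=-V'/2$. Assume $|a_j|\le R$ and $T\le T_0$. The particles solve
\[
 d\lambda_i=\sqrt{\tfrac2{\beta n}}\,dB_i+\frac1n\sum_{j\ne i}\frac{ds}{\lambda_i-\lambda_j}+b(\lambda_i)\,ds ,
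\]
in the sense of \cite{CL} when $\beta<1$. Let $\mu_s$ be the solution of the McKean--Vlasov equation
\begin{equation}\label{MV}
 \frac d{ds}\int f\,d\mu_s=\frac12\iint\frac{f'(x)-f'(y)}{x-y}\,d\mu_s\,d\mu_s+\int bf'\,d\mu_s
\end{equation}
with $\mu_0=\frac1n\sum_j\delta_{a_j}$. Set $E_s=\max\operatorname{supp}\mu_s$, $g_s(z)=\int(z-x)^{-1}\mu_s(dx)$ and $v_s=g_s+b$.

Solve $\dot z=v_s(z)$ backwards from $z_T=y>E_T$, and let $u$ be the limit of $z_0$ as $y\downarrow E_T$. Thus a test particle started at $u$ is caught by the bulk exactly at time $T$. By Lemma~\ref{l:edge}, $u>a_1$, and $g_T(E_T)-g_T(E_T+x)\sim\sqrt{\mathcal Ax}$ as $x\downarrow0$ for some $\mathcal A>0$. Define
\begin{equation}\label{LDBM}
 \chi=n^{-2/3}\mathcal A^{-1/3},\qquad\zeta=n\chi^2,\qquad
 \cL=\frac{(u-a_1)^{-3}}{\sum_j(u-a_j)^{-3}} .
\end{equation}
If the backward solutions escape to $+\infty$, put $u=\infty$ and $\cL=1/n$.

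When $V=0$ everything is explicit:
\[
 \frac Tn\sum_j\frac1{(u-a_j)^2}=1,\qquad E_T=u+\frac Tn\sum_j\frac1{u-a_j},\qquad
 \chi=\frac Tn\Bigl(\sum_j\frac1{(u-a_j)^3}\Bigr)^{1/3}.
\]
In this case Brownian scaling removes the restrictions $|a_j|\le R$ and $T\le T_0$.

\paragraph{The $\beta$-corners process.}
Time is an integer and row $s$ has $n-s$ particles. The next row consists of the zeros of the polynomial $\prod_j(z-\lambda_j)\sum_j\gamma_j/(z-\lambda_j)$, where the $\gamma_j$ are independent Gamma variables of shape $\theta$ and mean one. This is the Dixon--Anderson transition \cite[Chapter 4]{For}. Put $\cB_s(z)=\sum_j(z-\lambda_j(s))^{-1}$.

\paragraph{Jack--Bernoulli walks.}
Fix $\varphi>0$ and assume $a_i-a_{i+1}\in\theta+\mathbb Z_{\ge0}$. In one step $\lambda_i$ becomes $\lambda_i+e_i-1$, where $e\in\{0,1\}^n$ has probability
\[
 \frac{\varphi^{\sum e_i}}{(1+\varphi)^n}\prod_{i<j}\frac{\lambda_i-\lambda_j+\theta(e_i-e_j)}{\lambda_i-\lambda_j}.
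\]
This is the ascending Jack process of \cite{GH,HXX}, in lattice units and in a frame moving at unit speed. For $\theta=1$ it describes nonintersecting Bernoulli walks. Put $\cB_s(z)=1+\varphi\prod_j\bigl(1+\theta/(z-\lambda_j(s))\bigr)$.

\medskip
For both discrete models let $v=-1/\cB_0$ and $E_s=\inf_{z>a_1}(z+sv(z))$. We assume that for $s=T$ the infimum is attained at some $u>a_1$, so that $T|v'(u)|=1$. This means $T>\operatorname{Res}_{a_1}\cB_0$, together with $T<n$ for corners; otherwise there is no soft edge to rescale. Put $\xi=-v(u)$. Let $\sigma=\xi^2$ for corners and $\sigma=\theta\xi(1-\xi)$ for walks. Define
\begin{equation}\label{Ldisc}
 \chi=T\Bigl(\frac{\sigma^2v''(u)}2\Bigr)^{1/3},\qquad\zeta=\frac{\chi^2}\sigma,\qquad
 \cL=\frac{2\sigma}{(u-a_1)^3\,v''(u)} .
\end{equation}
For corners this reads $\cL=y_1^3/\sum_jy_j(y_j-\bar y)^2$, with $y_j=(u-a_j)^{-1}$ and $\bar y=\sum y_j^2/\sum y_j$. In all three models $E_s,\chi,\zeta$ are the quantities used in \cite{HXX}, computed from the actual initial configuration instead of its limit.

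\subsection{Main results}

Let $\mathsf e_s$ be a deterministic function, depending on $n$. We say that the system \emph{converges to $\ALE$ with centering $\mathsf e$} if the following hold. First, the rescaled system is defined on a growing time interval and has vanishing steps: $T/\zeta\to\infty$, with $\zeta\to\infty$ for corners and $\chi\to\infty$ for walks. Second, for all $k$ and $\sT$,
\[
 \Bigl(\frac{\lambda_i(T+\zeta t)-\mathsf e_{T+\zeta t}}{\chi}\Bigr)_{i\le k}\Longrightarrow(\mathcal A_i^\beta(t))_{i\le k}
 \quad\text{in }C([-\sT,\sT],\R^k).
\]
Discrete paths are interpolated linearly.

\begin{theorem}[Lindeberg criterion]\label{t:main}
For every $\beta>0$ and each of the three models, the following are equivalent.
\begin{enumerate}
\item[(a)] $\cL\to0$.
\item[(b)] The system converges to $\ALE$ with centering $E_s$.
\item[(c)] The system converges to $\ALE$ with some deterministic centering.
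\end{enumerate}
\end{theorem}

Random initial data with $\cL\to0$ in probability are covered by conditioning. For DBM with $T\asymp1$, condition (a) holds as soon as $u-a_1\gg n^{-1/3}$. So outliers are allowed all the way to the critical window of \cite{BBP}.

\begin{corollary}\label{c:main}
DBM converges to $\ALE$ with centering $E_s$ in each of the following cases.
\begin{enumerate}
\item[(i)] $T$ is fixed, $\mu_0\to\mu_0^\infty$ weakly, and $a_1\to\max\operatorname{supp}\mu_0^\infty$. The solution $\mu_s^\infty$ of \eqref{MV}, with right edge $E_s^\infty$, satisfies $\int(E_s^\infty-x)^{-2}\mu_s^\infty(dx)=\infty$ for some $s<T$. (This holds at a square-root edge.)
\item[(ii)] For a fixed $\mathfrak b>0$ and some $\eta=\eta_n\in[0,\mathfrak b]$, we have $\mu_0([a_1-x,a_1])\ge\mathfrak bx^{3/2}$ for $\eta\le x\le\mathfrak b$. Moreover $T\ge C\sqrt\eta$ with $C=C(V,R,T_0,\mathfrak b)$, and $n^{1/3}T\to\infty$.
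\end{enumerate}
For $V=0$ and $a_j=-(j/n)^{2/3}$, convergence holds if and only if $n^{1/3}T\to\infty$.
\end{corollary}

\subsection{Proof outline and main novelties}

Let $z_s$ be the real characteristic that starts at $u$ and touches the edge at time $T$. The neighboring characteristics focus at that time.

\emph{Step 1: almost conserved quantities.}
We expand the Stieltjes transform at $z_s$, in a coordinate that shrinks with the focusing characteristics. In the matching clock, the whole evolution from time $0$ to time $T-L\zeta$ has length $O(1/L)$. The Taylor coefficients beyond the first two are sums of powers of inverse distances to the particles. The third coefficient therefore bounds all higher ones and keeps the top particle away from $z_s$. The system closes, and the first four coefficients barely move (Proposition~\ref{p:cons}). This is the main new step. It loses no power of $\log n$, so $\cL$ may tend to zero arbitrarily slowly. It uses only real spectral parameters, so $V$ need not be analytic.

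\emph{Step 2: identification of the limit.}
When $\cL\to0$, the four coefficients are close to $(0,0,1,0)$. We show that this forces the Airy asymptotics required in \cite{HZ}. The local law needed here is proved for the limiting process, where $n$ no longer appears.

\emph{Step 3: necessity.}
If $\cL\not\to0$, the fourth coefficient stays away from zero. At rescaled time $-\tau$ one of the first few gaps is then of order $\tau$, which a stationary limit does not allow.

\subsection{Comparison with previous results}

\paragraph{The theorem of Huang, Xu and Xu.}
For DBM, Corollary~\ref{c:main}(i) removes from \cite[Theorem 5.1]{HXX} the analyticity of $V$, the $O(1/n)$ rate, and all conditions at the left edge. Without a rate the centering must depend on $n$. Theorem~\ref{t:main} further allows outliers, short times and data with no limit, and it gives the converse. For the discrete models it makes the corresponding improvements when the weights are constant. It includes, for example, corners with $T/n\to0$ or $T/n\to1$.

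We do \emph{not} treat the spatially varying weights and nonlinear interaction maps that \cite{HXX} allows in the discrete models. A sharp criterion for those remains open.

\paragraph{General initial data.}
Tracy--Widom fluctuations for DBM were proved in \cite{LY,AdH,AgH} for $\beta\ge1$, at times $T\ge n^{-1/3+c}$ and under square-root bounds on the density. The mass condition in Corollary~\ref{c:main}(ii) is taken from \cite{AgH}. We remove the factor $n^c$ and the further density bounds, and obtain trajectories for all $\beta>0$, but without a rate of convergence. Macroscopic confinement from arbitrary data is proved in \cite{HX}.

\paragraph{Solvable cases.}
For $\beta=2$, sufficient conditions for Airy limits come from determinantal formulas; see \cite{CP,NV} for DBM and \cite{DM,DNV} for tilings and walks. Special initial data for general $\beta$ are treated in \cite{GXZ,KX,Xu}. To our knowledge the equivalence in Theorem~\ref{t:main} is new even for $\beta=2$ and $V=0$.

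\paragraph{Sources of the methods.}
The estimate along complex characteristics in Section~\ref{s:id} is a version of the method of \cite{HL,AdH}. Newton's equation for real characteristics, and the description of the edge as a simple critical point, are taken from \cite[Appendix C]{HXX}. Controlling the top particle by a real barrier is in the spirit of \cite{BSS}. The shrinking coordinate is the classical lens transform, which appears for $\beta=2$ in \cite{AL}. The identity \eqref{dual} is a Cauchy determinant duality of the type studied in \cite{KN}.

\paragraph{Organization of the paper.}
Section~\ref{s:prelim} fixes the framework and Section~\ref{s:step} proves the global and one-step estimates. Section~\ref{s:evol} follows the critical characteristic. Section~\ref{s:conv} proves Theorem~\ref{t:main} and Corollary~\ref{c:main}. Unless stated otherwise, constants depend only on $\beta,V,R,T_0,\varphi$.

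\section{Preliminaries and general framework}\label{s:prelim}

\subsection{The Airy$_\beta$ line ensemble}

A Nevanlinna function is a holomorphic map $Y:\mathbb H\to\mathbb H\cup\R$, extended by reflection. It is \emph{particle-generated} if its representing measure is a locally finite sum of unit masses. Write
\[
 c_\beta=\frac{2-\beta}{2\beta},\qquad
 \mathcal Q_Y(w,w')=\frac2\beta\,\partial_w\partial_{w'}\frac{Y(w)-Y(w')}{w-w'} .
\]

\begin{theorem}[Huang--Zhang {\cite[Theorem 1.15]{HZ}}]\label{t:HZ}
Let $(\widehat Y_t)_{t\in\R}$ be a continuous process of particle-generated Nevanlinna functions with the following two properties.
\begin{enumerate}
\item[(i)] There are $\mathfrak d>0$, times $t_j\to-\infty$ and tight random variables $C_j$ such that all poles of $\widehat Y_{t_j}$ are at most $C_j$, and
\[
 |\widehat Y_{t_j}(w)-\sqrt w|\le C_j\frac{(\Im\sqrt w)^{1-\mathfrak d}}{\Im w}\qquad\text{for }\Im w\ge C_j\sqrt{1+(\Re w)_+}.
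\]
\item[(ii)] $d\widehat Y=dM+(\widehat Y\widehat Y'+c_\beta\widehat Y''-\frac12)\,dt$, where $M$ is a continuous martingale with $M(\bar w)=\overline{M(w)}$ and $d\langle M(w),M(w')\rangle=\mathcal Q_{\widehat Y}(w,w')\,dt$.
\end{enumerate}
Then the poles of $\widehat Y$ form a line ensemble with law $\ALE$.
\end{theorem}

We use some standard consequences of the Nevanlinna representation. With $\eta=\Im w$,
\begin{equation}\label{nev}
 |Y'(w)|\le\frac{\Im Y(w)}\eta,\qquad|Y''(w)|\le\frac{2\Im Y(w)}{\eta^2},\qquad
 \mathcal Q_Y(w,\bar w)\le\frac{2\Im Y(w)}{\beta\eta^3}.
\end{equation}
A family of Nevanlinna functions is precompact if $Y(\ri)$ is bounded. It is also precompact if there are no poles in $(-c,\infty)$ and $Y(0),Y'(0)$ are bounded. Convergence implies vague convergence of the measures, and it extends to any common interval free of poles.

Suppose that $\tau>0$ and that the measure of $Y$ is $\sum_j\omega_j\delta_{-\tau d_j}$ with $0<d_1\le d_2\le\cdots$. Then
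\begin{equation}\label{taylor}
 H(w):=\tau\bigl(w-Y(\tau w)\bigr)=A_0+A_1w+A_2w^2-w^3\sum_j\frac{\omega_j}{d_j^3(w+d_j)} .
\end{equation}
The Taylor coefficients $A_k$ of $H$ at zero satisfy $A_2=\sum\omega_jd_j^{-3}$ and $A_3=-\sum\omega_jd_j^{-4}$.

\subsection{Empirical measure and characteristic flow}\label{s:loc}

Consider DBM. Equation \eqref{MV} has a unique solution. There is $R_1$ such that, for $s\le T_0+1$, the support of $\mu_s$ lies in $[-R_1,R_1]$, and with probability $1-o(1)$ so do all particles. See \cite[Theorem 2.4, Proposition 2.5]{HL}, and \cite[Section 4.4.2]{HXX} for general $\beta$.

From now on we replace $b$ by a compactly supported $C^5$ function equal to it on $[-R_1-1,R_1+1]$. This affects neither $\mu_s$ nor the convergence in question. It can change $u$ only if the backward solutions reach $R_1+1$. In that case \eqref{dist} below, which needs only $\sup b'<\infty$, gives $u-a_1\ge c$ for both choices of $b$. Both ratios $\cL$ are then $O(1/n)$.

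Let $\mu_s^n$ be the empirical measure. It\^o's formula gives \eqref{MV} for $\mu_s^n$, with the additional terms
\begin{equation}\label{ito}
 \frac{c_\beta}n\int f''\,d\mu_s^n\,ds+\sqrt{\tfrac2{\beta n^3}}\sum_if'(\lambda_i)\,dB_i .
\end{equation}
Put $b[z,z,x]=\int_0^1(1-r)b''(z+r(x-z))\,dr$ and
\[
 F_s(z)=b(z)b'(z)+\int b[z,z,x]\,\mu_s(dx).
\]
Define $F_s^n$ in the same way from $\mu_s^n$. Both are uniformly bounded in $C^3(\R)$. Let $G_s(z)=\int(z-x)^{-1}\mu^n_s(dx)$ and $U_s=G_s+b$. Take $f=(z-x)^{-1}$ and expand $b(x)$ at $z$. For real $z$ to the right of the supports this gives
\begin{equation}\label{burgers}
 \partial_sv+vv'=F,\qquad dU=\Bigl(-UU'+F^n+\frac{c_\beta}nG''\Bigr)ds+\text{martingale}.
\end{equation}

For $x>E_0$ let $z_s(x)$ solve $\ddot z=F_s(z)$ with $z_0=x$ and $\dot z_0=v_0(x)$. For the discrete models let $z_s(x)=x+sv(x)$. In all cases $z_s=z_s(u)$ is the \emph{critical characteristic}.

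\subsection{The rescaled Stieltjes transform}

For $s=T+\zeta t$ put $x_j(t)=(\lambda_j(s)-z_s)/\chi$ and
\begin{equation}\label{Y}
 Y_t(w)=\begin{cases}
 -n\chi\bigl(G_s(z_s+\chi w)+b(z_s)-\dot z_s\bigr),&\text{DBM},\\[2pt]
 \eps^{-1}\bigl(1-\xi\cB_s(z_s+\chi w)\bigr),\quad\eps:=\sigma/(\xi\chi),&\text{discrete models}.
 \end{cases}
\end{equation}
Set $\eps=0$ for DBM. For corners $\eps=\zeta^{-1/2}$. For walks $\eps=\theta(1-\xi)/\chi\asymp1/\chi$, because $0<\xi<1/(1+\varphi)$. So the vanishing of the steps means exactly that $\eps\to0$.

For DBM and corners, $Y_t(w)=\sum_j(x_j-w)^{-1}$ plus a real constant. For walks,
\begin{equation}\label{prod}
 1-\frac\theta\chi Y_t(w)=\frac{\varphi\xi}{1-\xi}\prod_j\Bigl(1+\frac{\theta/\chi}{w-x_j}\Bigr).
\end{equation}
Here zeros and poles interlace, so $Y_t$ is again Nevanlinna. By \eqref{prod}, $-\frac\chi\theta\log(1-\frac\theta\chi Y_t)$ is the Nevanlinna function of the measure that spreads unit mass over each interval $[x_j-\theta/\chi,x_j]$. Hence all three models have the following property.
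\begin{itemize}
\item[(P)] If $\eps\to0$ and functions \eqref{Y} converge to $Y$, then $\sum_j\delta_{x_j}$ converges vaguely to the measure of $Y$. In particular $Y$ is particle-generated.
\end{itemize}

\section{Global and one-step estimates}\label{s:step}

\subsection{Dyson Brownian motion}

\begin{proposition}\label{p:global}
For $s\le T_0+1$ and $k=0,1,2$, we have $\E\|\partial_z^k(F_s^n-F_s)\|_\infty\le Cn^{-1+k/3}$.
\end{proposition}

\begin{proof}
Let $\nu=\mu_s^n-\mu_s$, $\bar\mu=(\mu_s^n+\mu_s)/2$ and $\hat\nu(\eta)=\int e^{\ri\eta x}d\nu$. Write $\langle\eta\rangle=1+|\eta|$ and $\phi(\eta)=\langle\eta\rangle^{-5}$, and set
\[
 \|\nu\|^2=\int_\R\frac{\phi(\eta)}{|\eta|}\,|\hat\nu(\eta)|^2\,d\eta .
\]
We compute the drift of $\|\nu\|^2$ from \eqref{MV} and \eqref{ito}.

For $\eta>0$ the interaction contributes $-\eta\int_0^\eta\hat\nu(\eta')\hat{\bar\mu}(\eta-\eta')\,d\eta'$ to the drift of $\hat\nu(\eta)$. Its contribution to the drift of $\|\nu\|^2$ is therefore
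\[
 -2\iint_{\R_+^2}\phi(\eta\vee\eta')\,\hat{\bar\mu}(\eta-\eta')\,\hat\nu(\eta')\overline{\hat\nu(\eta)}
 =2\int_0^\infty\phi'(r)\int\Bigl|\int_0^re^{-\ri\eta x}\hat\nu(\eta)\,d\eta\Bigr|^2\bar\mu(dx)\,dr\le0 .
\]

Let $\psi(\eta)=\operatorname{sgn}(\eta)\phi(\eta)$. After symmetrization, the potential contributes
\[
 \frac\ri{2\pi}\iint\bigl(\psi(\eta)-\psi(\eta')\bigr)\,\hat b(\eta-\eta')\,\hat\nu(\eta')\overline{\hat\nu(\eta)}\,d\eta\,d\eta' .
\]
We have $|\psi(\eta)-\psi(\eta')|\le C\langle\eta-\eta'\rangle^3\langle\eta\rangle^{-3}\langle\eta'\rangle^{-3}$. Indeed, let $|\eta'|\le|\eta|$. If $|\eta-\eta'|<|\eta|/2$, use the mean value theorem. Otherwise use $\langle\eta\rangle\le2\langle\eta-\eta'\rangle$. Since $\langle\eta\rangle^3\hat b$ is integrable, Young's inequality bounds this contribution by $C\|\nu\|^2$.

The terms \eqref{ito} contribute at most $C\|\nu\|/n+C/n^2$, because $\int\phi(\eta)(|\eta|+|\eta|^3)\,d\eta<\infty$. As $\nu=0$ at time zero, Gr\"onwall's inequality gives $\E\|\nu\|^2\le C/n^2$.

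The functions $x\mapsto b[z,z,x]$ are bounded in $H^3(\R)$ uniformly in $z$, and $\|\nu\|_{H^{-3}}\le C\|\nu\|$. This proves the case $k=0$. The other cases follow from the uniform $C^3$ bound and the inequality $\|f^{(k)}\|_\infty\le C\|f\|_\infty^{1-k/3}\|f'''\|_\infty^{k/3}$.
\end{proof}

\subsection{The discrete models}

Condition on the configuration at time $s$, and write $\cB=\cB_s$ and $\cB^+=\cB_{s+1}$. Let $\vartheta=1/\theta$ for corners and $\vartheta=\theta$ for walks.

\begin{lemma}\label{l:step}
There is a centered random function $X$, holomorphic off $(-\infty,\lambda_1]$ and real on $(\lambda_1,\infty)$, such that
\begin{align*}
 \cB^+&=\cB+\frac{\cB'}{\cB}+\frac{X'}{1+X}&&\text{for corners},\\
 \cB^+(z)&=\cB(z)+\frac{\cB(z+1)-\cB(z)}{\cB(z+1)}-\cB(z)\Bigl(1-\frac1{\cB(z+1)}\Bigr)\frac{X(z+1)-X(z)}{1+X(z+1)}&&\text{for walks}.
\end{align*}
Its covariance is
\[
 \E X(z)X(z')=\vartheta\,\frac{1/\cB(z)-1/\cB(z')}{z-z'} .
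\]
For corners, $\E|X|^4\le C(\E|X|^2)^2$. For walks, suppose that a disc of radius $r\ge1$ about $z$ avoids $(-\infty,\lambda_1]$, and that $|1/\cB-\xi|\le\varkappa\le1$ on it. Then $\E|X(z)|^4\le C\varkappa/r^2$.
\end{lemma}

\begin{proof}
For corners take $X=\cB^{-1}\sum_j(\gamma_j-1)/(z-\lambda_j)$. The new characteristic polynomial is proportional to the old one times $\cB(1+X)$. The moment statements follow from independence.

For walks put $\mathcal R(z)=\prod_i(1+\theta/(z-\lambda_i))^{e_i}$ and $1+X=(1+\varphi)\mathcal R/\cB$. Then $\cB^+(z)-1=(\cB(z+1)-1)\mathcal R(z)/\mathcal R(z+1)$, which is the stated formula.

To compute moments, let $y_i=\lambda_i-\theta$ and let $\Delta$ denote the Vandermonde product. For $k\le n$,
\[
 \frac{\Delta(y)\Delta(z_1,\dots,z_k)}{\prod_{a,i}(z_a-y_i)}
 =\pm\det\Bigl[\frac1{z_1-y_i},\dots,\frac1{z_k-y_i},1,y_i,\dots,y_i^{n-k-1}\Bigr]_{i\le n}.
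\]
Apply the operator $f(y)\mapsto(f(y)+\varphi f(y+\theta))/(1+\varphi)$ in every variable $y_i$. It acts unitriangularly on the polynomial columns. On the column of $z_a$ it acts as the same operator in $z_a$, with shift $-\theta$. Dividing by the left side, and writing $p_a=1-1/\cB(z_a)$, we obtain
\begin{equation}\label{dual}
 \E\prod_{a=1}^k(1+X(z_a))=\sum_{e\in\{0,1\}^k}\prod_{a<a'}\Bigl(1-\theta\frac{e_a-e_{a'}}{z_a-z_{a'}}\Bigr)\prod_ap_a^{e_a}(1-p_a)^{1-e_a}.
\end{equation}
The cases $k=1,2$ give the mean and the covariance.

Now let $k\le4$, with the points in the given disc or its conjugate and at mutual distances at least $cr$. The right side of \eqref{dual} equals
\[
 1-\theta\sum_{a<a'}\frac{p_a-p_{a'}}{z_a-z_{a'}}+Q,
\]
where $Q$ is a polynomial in the $p_a$ with coefficients $O(r^{-2})$. When all $p_a$ are equal, the right side of \eqref{dual} is $1$, by the same triangularity. So $Q$ vanishes there, and $|Q|\le C\varkappa/r^2$. Inclusion--exclusion removes the constant and the pair terms, and gives $|\E\prod_{a\le4}X(z_a)|\le C\varkappa/r^2$.

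Finally, choose circles about $z,z,\bar z,\bar z$, of radii less than $r$ and at mutual distances at least $cr$. The maximum principle in each variable gives the bound on $\E|X(z)|^4$.
\end{proof}

We restate the lemma in the variable $w=(z-z_s)/\chi$, assuming that $\eps$ is small. Put $\delta=\xi/\chi$. Let $\rho=0$ for corners and $\rho=1/\chi$ for walks. Then
\begin{equation}\label{small}
 \delta\eps=1/\zeta,\qquad\delta+\rho\le C\eps .
\end{equation}
Write $f_\rho=f(\cdot+\rho)$ and $D_\rho f=(f_\rho-f)/\rho$, with $D_0f=f'$. Since $z_{s+1}=z_s-\xi$, one step takes $Y$ to
\begin{equation}\label{Ystep}
 Y^+(w)=\Bigl[Y+\delta\frac{D_\rho Y}{1-\eps Y_\rho}+\kappa\frac{D_\rho X}{1+X_\rho}\Bigr](w-\delta).
\end{equation}
Here $\kappa=-1$ for corners, and $\kappa=\frac{(1-\eps Y)(1-\xi-\eps Y_\rho)}{\theta(1-\xi)(1-\eps Y_\rho)}$ for walks.

With $\Theta=Y/(1-\eps Y)$ we have $1/\cB=\xi+\xi\eps\Theta$. Therefore
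\begin{equation}\label{cov}
 \E X(w)X(w')=\frac\vartheta\zeta\,\frac{\Theta(w)-\Theta(w')}{w-w'} .
\end{equation}
Suppose that $\tau\ge1$, and that $\Theta(\tau\,\cdot)$ is bounded on a fixed disc that avoids $(-\infty,x_1/\tau]$. Let $\|X\|$ be the supremum of $|X(\tau\,\cdot)|$ on a smaller disc. The lemma and subharmonicity give
\begin{equation}\label{mom}
 \E\|X\|^2\le\frac C{\zeta\tau},\qquad\E\|X\|^4\le\frac{C\eps}{\zeta\tau^2}.
\end{equation}
For walks we used the lemma with $\varkappa=C\xi\eps$ and $r=c\chi\tau$.

\section{Evolution of the Stieltjes transform}\label{s:evol}

\subsection{Deterministic limit and regular edge}

The next lemma concerns DBM with $T\le T_0+1$. In it $\mu_0$ may be any probability measure on $[-R,R]$. Write $J_s=\partial_xz_s(u)$.

\begin{lemma}\label{l:edge}
\textup{(i)} Let $K=\sup b'_+$. For $y>E_T$ the backward solution $z$ of $\dot z=v_s(z)$ exists on $[0,T]$, and
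\begin{equation}\label{dist}
 z_s-E_s\ge e^{-K(s'-s)}(z_{s'}-E_{s'})\quad(s\le s'),\qquad|g_s'(z_s)|\le\frac1{T-s}+C .
\end{equation}
In particular $u>E_0$ if $\mu_0$ has an atom at $E_0$.

\textup{(ii)} Suppose $u>E_0$. Then $z_s(u)>E_s$ for $s<T$, and $z_T(u)=E_T$. The point $u$ is the largest zero of $\partial_xz_T$. Define $T_*=-1/\dot J_T$ and $W_s=v_0''(u)+\int_0^sJ_r^3F_r''(z_r)\,dr$. Then
\[
 J_s\asymp\frac{T-s}T,\qquad T_*\asymp T,\qquad\partial_x^2z_T(u)=T_*W_T,\qquad W_T\asymp g_0''(u)\ge cT^{-3/2}.
\]
Moreover $g_T(E_T)-g_T(E_T+x)\sim\sqrt{\mathcal Ax}$ with $\mathcal A=2/(T_*^3W_T)$.
\end{lemma}

\begin{proof}
(i) By \eqref{MV} and convexity, $\int(x-y+\|b\|_\infty s)_+^3\,d\mu_s$ is nondecreasing in $s$ for each $y$. Hence $E_s\le E_{s'}+C(s'-s)$ for $s<s'$. So the backward solution continues as long as it stays a positive distance from $E_s$. Along it, the moments $q_k=\int(z_s-x)^{-k}d\mu_s$ satisfy
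\begin{equation}\label{qk}
 \dot q_k=\frac k2\sum_{\substack{i+j=k+2\\i,j\ge2}}q_iq_j-k\int\frac{b(z_s)-b(x)}{z_s-x}\,\frac{\mu_s(dx)}{(z_s-x)^k}.
\end{equation}
Thus $\dot q_k\ge-kKq_k$. Taking $k$th roots and letting $k\to\infty$ gives the first bound in \eqref{dist}, and with it existence.

By \eqref{burgers}, $\ddot z=F_s(z)$. The quantity $\varsigma=-v_s'(z_s)=q_2-b'(z_s)$ solves $\dot\varsigma=\varsigma^2-F_s'(z_s)$. It does not blow up on $[0,T]$, so
\begin{equation}\label{ric}
 -K\le\varsigma\le(T-s)^{-1}+C .
\end{equation}
This gives the second bound.

(ii) The backward solutions are the curves $z_s(x)$ with $x>u$. On them $\partial_xz_s=\exp(-\int_0^s\varsigma)>0$. By continuity and \eqref{ric}, $z_T(u)=E_T$ and $J_s>0$ for $s<T$.

We claim that if $q_2\le B$ on $[0,s_1]$ along such a curve, then $z_{s_1}-E_{s_1}\ge c(B,u-E_0)>0$. Put $\varrho_s=9e^{\Gamma s}/(u-E_0)$. We show by induction on $k\ge2$ that $q_k\le4B\varrho_s^{k-2}/k^2$. For $k\ge3$ this holds strictly at $s=0$. Consider a first time of equality. By \eqref{qk} and $\sum_{i+j=k+2}(ij)^{-2}\le C/k^2$, we have $\dot q_k\le Ck(B+1)q_k$ at that time. The right side of the claimed bound grows at rate $\Gamma(k-2)$. This is a contradiction if $\Gamma$ is a large multiple of $B+1$. Letting $k\to\infty$ proves the claim.

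Now let $x\downarrow u$. The claim and \eqref{ric} give $z_s(u)>E_s$ for $s<T$. If $J_T$ were positive, then $\varsigma=-\partial_x\dot z_s/\partial_xz_s$ would stay bounded on $[0,T]$ as $x\downarrow u$. The claim would then contradict $z_T(x)\to E_T$. Hence $J_T=0$.

Since $\ddot J=F_s'(z_s)J$ and $J_T=0$, along the critical characteristic we have $\varsigma=(T-s)^{-1}+O(T-s)$ for $T-s\le c$. With \eqref{ric} this gives $\varsigma=(T-s)^{-1}+O(1)$ on $[0,T)$. The bounds on $J$ and $T_*$ follow.

The Wronskian $J\,\partial_x^2\dot z-\dot J\,\partial_x^2z$ has derivative $J^3F''$, so it equals $W_s$. At time $T$ it equals $\partial_x^2z_T/T_*$. For $s<T$ it equals $J_s^3v_s''(z_s)$, so that $W_T=J_s^3(g_s''(z_s)+O(1))$. By H\"older's inequality, $g_s''(z_s)\ge2q_2^{3/2}\ge(T-s)^{-3/2}$ when $T-s\le c$.

If $T\le c$, take $s=0$ to get $W_T\asymp g_0''(u)\ge T^{-3/2}$. If $T>c$, take $s=T-c$ to get $W_T\gtrsim1$. In this case we also have $W_T=g_0''(u)+O(1)$. Moreover $g_0''(u)\gtrsim1$, because $\dot z\ge b$ gives $u\le C$. So again $W_T\asymp g_0''(u)$.

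The last assertion follows from $z_T(x)-E_T\sim T_*W_T(x-u)^2/2$ and $\dot z_T(x)-\dot z_T(u)\sim-(x-u)/T_*$.
\end{proof}

Define a length $h$ by $h^{-3}=nW_T/2$ for DBM and $h^{-3}=v''(u)/(2\sigma)$ for the discrete models. For the latter put $T_*=T$. Then in all three models
\begin{equation}\label{h}
 h\zeta=T_*\chi,\qquad\tfrac12h^2\,\partial_x^2z_T(u)=\chi,\qquad\cL\asymp\Bigl(\frac h{u-a_1}\Bigr)^3 ,
\end{equation}
with equality in the last relation for the discrete models. For DBM we also have
\begin{equation}\label{hDBM}
 h^{-3}\asymp\sum_j(u-a_j)^{-3},\qquad nh^3\le C,\qquad\zeta=\frac{T_*^2}{nh^2}.
\end{equation}

\subsection{Change of the observation time}

\begin{lemma}\label{l:base}
Suppose $\cL\to0$. Then $T/\zeta\to\infty$ and $\eps\to0$. Let $T^\circ=T+\zeta t_n$ be a time of the model with $t_n\to2p\in\R$, and mark the quantities attached to $T^\circ$ by $^\circ$. Then $\cL^\circ\to0$, $\chi^\circ/\chi\to1$ and $\zeta^\circ/\zeta\to1$. At the model time $s=T+\zeta t$,
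\begin{equation}\label{shear}
 Y^\circ(w)=(1+o(1))\,Y_t\bigl(p^2-tp+o(1)+(1+o(1))w\bigr)-p+o(1).
\end{equation}
The errors are real, deterministic and locally uniform in $t$. Finally, $(E_s-z_s)/\chi\to-t^2/4$ locally uniformly.
\end{lemma}

\begin{proof}
Put $Z(t,p)=(z_{T+\zeta t}(u+hp)-z_{T+\zeta t}(u))/\chi$. We show that $Z\to p^2-tp$ locally uniformly, together with the derivatives $\partial_t,\partial_p,\partial_t\partial_p,\partial_p^2$. We also show that $u^\circ=u+h(p+o(1))$.

\emph{Discrete models.} Since $1/\cB_0$ is Nevanlinna, $v(z)$ is a nonincreasing affine function plus $\sum_i\nu_i/(z-y_i)$, with $\nu_i\ge0$ and $y_i<a_1$. Hence $|v'(u)|\ge(u-a_1)v''(u)/2$, and so
\[
 T/\zeta=h^2|v'(u)|/\sigma\ge(u-a_1)/h\to\infty .
\]
Next, $E_T\le a_1$ gives $T\xi\ge u-a_1$, so $\eps=h/(T\xi)\to0$. Finally $v''(u+hp)/v''(u)\to1$. By \eqref{h}, $\partial_pZ(t,0)=-t$ and $\partial_p^2Z\to2$, which gives the convergence of $Z$. Convexity of $v$ locates $u^\circ$.

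\emph{DBM.} By \eqref{hDBM} and \eqref{dist},
\[
 T/\zeta\asymp nh^2/T\gtrsim h^2\sum_j(u-a_j)^{-2}\gtrsim(u-a_1)/h\to\infty .
\]
In particular $\zeta\to0$.

View the solution of $\ddot z=F_s(z)$ as a function of $(z_0,T\dot z_0)$. For $s\le\min(2T,T_0+1)$ its derivatives of orders one to three are bounded, and they stay bounded after applying $T\partial_s$. For $|x-u|=O(h)$ we have
\[
 T|v_0'|\le C,\qquad|v_0''|\le CW_T,\qquad|v_0'''|\le CW_T/(u-a_1).
\]
Also $TW_T\ge c$ and $u-a_1\le C$. The chain rule and \eqref{h} give $\partial_p^3Z=O(h/(u-a_1))$ and $\partial_t\partial_p^2Z=O(\zeta/T)$. Moreover $\partial_p^2Z(0,0)=2$, and $\partial_pZ(t,0)=hJ_{T+\zeta t}/\chi\to-t$ in $C^1$. This gives the convergence of $Z$.

Let $P=2|p|+1$. On $[u-hP,u+hP]$, the function $\partial_xz_{T^\circ}$ has exactly one zero, at $u+h(p+o(1))$. We must exclude zeros $x>u+hP$. For such $x$, $\partial_xz_s(x)>0$ when $s\le T$. Since $|g_T'|$ decreases on $(E_T,\infty)$, the value of $\varsigma$ at time $T$ exceeds its value for $x=u+hP$ by at most $C$. It is therefore at most $(1+o(1))/(2P\zeta)$. The equation $\dot\varsigma=\varsigma^2-F'$ then has no blow-up before $T^\circ$. So there are no further zeros, and Lemma~\ref{l:edge}(ii) identifies $u^\circ$.

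\emph{Conclusion.} In all models we now have $T_*^\circ/T_*\to1$, $\partial_x^2z_{T^\circ}(u^\circ)/\partial_x^2z_T(u)\to1$, and
\[
 (z^\circ_s-z_s)/\chi\to p^2-tp,\qquad\zeta(\dot z^\circ_s-\dot z_s)/\chi\to-p .
\]
For the discrete models the last limit says $\xi^\circ=\xi(1+\eps(p+o(1)))$, so $\sigma^\circ/\sigma\to1$. The claims about the scales and $\cL^\circ$ follow. Substitution in \eqref{Y} gives \eqref{shear}; for DBM note that $n\chi(b(z_s^\circ)-b(z_s))=O(\zeta)$. The last assertion is the case $s=T^\circ$, $t=2p$.
\end{proof}

\subsection{Stochastic evolution along the critical characteristic}

The next estimate does not assume $\cL\to0$. Let $A_k(\tau)$ be the coefficients in \eqref{taylor} for $Y=Y_{-\tau}$.

\begin{proposition}[Almost conserved coefficients]\label{p:cons}
Suppose $T/\zeta\to\infty$ and $\eps\to0$. There are constants $c,C$ and deterministic numbers $\Lambda_n\in[0,C]$ with the following properties. Along any subsequence, $\Lambda_n\to0$ if and only if $\cL\to0$. For fixed $L'\ge L\ge C$ and all large $n$, with probability at least $1-CL^{-1/4}$,
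\[
 x_1(-\tau)\le-c\tau,\qquad|A_0(\tau)|+|A_1(\tau)|+|A_2(\tau)-1|+|A_3(\tau)+\Lambda_n|\le L^{-1/4}
\]
hold simultaneously for all $\tau\in[L,L']$ such that $T-\zeta\tau$ is a time of the model.
\end{proposition}

\begin{proof}[Proof for DBM]
For $s\le T-L\zeta$ put $\ell_s=hJ_s$, $d_j=(z_s-\lambda_j(s))/\ell_s$ and $S_k=\sum_jd_j^{-k}$. Define
\begin{align*}
 \Psi_s(w)&=n\ell_s\bigl[U_s(z_s+\ell_sw)-\dot z_s-\dot\ell_sw\bigr]\\
 &=\sum_j\frac1{w+d_j}+n\ell_s\bigl[b(z_s+\ell_sw)-\dot z_s-\dot\ell_sw\bigr].
\end{align*}
Let $\alpha_k$ be its Taylor coefficients at zero. For $2\le k\le4$,
\[
 \alpha_k=(-1)^kS_{k+1}+O(nh^{k+1}).
\]
Initially $\alpha_0=\alpha_1=0$, $\alpha_2=W_0/W_T$ and $\alpha_3=-\Lambda_n+O(h)$, where $\Lambda_n:=S_4(0)$. Since $S_3(0)\asymp1$, we have $d_1^{-4}\le\Lambda_n\le C/d_1$ at time zero. As $\cL\asymp d_1^{-3}$, the numbers $\Lambda_n$ have the stated properties.

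Introduce the clock $dr=ds/(n\ell_s^2)$. By Lemma~\ref{l:edge} and \eqref{hDBM}, its total length is at most $C/L$. We have $\ddot z=F_s(z)$ and $\ddot\ell=F_s'(z)\ell$. So \eqref{burgers} becomes
\[
 d\Psi=\Bigl(-\Psi\Psi'+c_\beta\partial_w^2\sum_j\frac1{w+d_j}\Bigr)dr+dN
 +n\ell\bigl[F_s^n(z_s+\ell w)-F_s(z_s)-F_s'(z_s)\ell w\bigr]ds .
\]
The $k$th Taylor coefficient of the martingale $N$ has bracket $\frac2\beta(k+1)^2S_{2k+4}\,dr$.

Stop when $|\alpha_0|+|\alpha_1|+|\alpha_2-W_s/W_T|$ reaches $1$. Until then $S_3\le C$. Hence $d_1\ge c$, and $S_k\le S_3^{k/3}$ is bounded for each $k\ge3$. So $\alpha_0,\dots,\alpha_4$ are bounded. For $k\le3$, the $dr$-drift and the bracket of $\alpha_k$ are then $O(dr)$.

It remains to control the forcing term. Its coefficient of $w^2$ contains $n\ell^3F_s''(z_s)/2$, which is exactly $\dot W_s/W_T$. After this is removed, the forcing in $\alpha_k$ is at most $Cnh^{k+1}\|\partial_z^k(F^n_s-F_s)\|_\infty$ for $k\le2$. For $k=3$ it is at most $Cnh^4$. By Proposition~\ref{p:global} and $h\le Cn^{-1/3}$, all of these have expectation $O(n^{-1/3})$.

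By Doob's inequality, the expected maximal displacement of the stopped vector
\[
 (\alpha_0,\ \alpha_1,\ \alpha_2-W_s/W_T,\ \alpha_3)
\]
is at most $CL^{-1/2}+o(1)$. With probability $1-CL^{-1/4}$ its $\ell^1$ displacement stays below $L^{-1/4}/2$, and then the stop is never reached.

Finally let $s=T-\zeta\tau$ with $\tau\in[L,L']$. Then $\ell_s/\chi=\tau+o(1)$, $-n\ell_s\dot\ell_s=\tau+o(1)$, $n\ell_s^2=o(1)$ and $W_s/W_T=1+o(1)$. Hence $A_k(\tau)=\alpha_k+o(1)$ and $x_1=-d_1\ell_s/\chi\le-c\tau$.
\end{proof}

\begin{proof}[Proof for the discrete models]
Translate so that $E_T=0$, and put $m=T-s=\zeta\tau$. Then $z_s=m\xi$. We use the variable $w$ defined by
\[
 z=z_s+\chi\tau w=m\xi(1+\eps w).
\]
The function $\cB=m/z$ solves the noiseless recursions of Lemma~\ref{l:step} exactly. We measure the deviation from it by
\[
 \Phi(w)=\delta\bigl(z\cB_s(z)-m\bigr)=\tau\bigl[w-(1+\eps w)Y_{-\tau}(\tau w)\bigr],\qquad\Psi=(1+\eps w)\Phi .
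\]
Let $\alpha_k$ be the Taylor coefficients of $\Psi$ at zero.

\emph{Positivity.} Write $Y(w)=Y(\infty)+\sum_j\omega_j/(x_j-w)$ and $d_j=-x_j/\tau$, and suppose $d_1>0$. Division of polynomials gives
\[
 \Psi(w)=\text{affine}+\tau\eps\xi\cB_s(\infty)\,w^2+\sum_j\frac{\tilde\omega_j}{w+d_j},\qquad\tilde\omega_j=\omega_j(1-\eps d_j)^2 .
\]
Since $\cB_s(\infty)\ge0$, we get $\alpha_2\ge\sum\tilde\omega_jd_j^{-3}$ and $\alpha_3=-\sum\tilde\omega_jd_j^{-4}$.

For corners the top pole has weight $\omega_1\ge1$. For walks, the factors with $j>1$ in \eqref{prod} decrease on $[x_1,0]$. Therefore
\[
 \omega_1\ge\Bigl(1-\frac\theta\chi Y(0)\Bigr)\frac{|x_1|}{|x_1|+\theta/\chi},\qquad Y(0)=-\frac{\alpha_0}\tau .
\]
Assume now that
\begin{equation}\label{stop}
 |\alpha_0|+|\alpha_1|+|\alpha_2-1|<1 .
\end{equation}
In both models $\omega_1\ge\min(d_1,1)/4$ for large $n$. As $\alpha_2\le2$, this forces $d_1\ge1/6$. It follows that $\Psi$ and $\Phi$ are bounded on $|w|\le1/12$.

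\emph{Initial values.} At $s=0$, the relations $\cB_0(u)=1/\xi$ and $T|v'(u)|=1$ give $\alpha_0=\alpha_1=0$. The definition of $h$ gives $\alpha_2=1$. Set $\Lambda_n=-\alpha_3$. Then $\tilde\omega_1d_1^{-4}\le\Lambda_n\le1/d_1$ with $d_1=\cL^{-1/3}$. So $\Lambda_n$ has the stated properties.

\emph{One step.} Let $\hat\rho=\rho/\tau$, and regard $X$ and $\kappa$ as functions of the present variable $w$. Lemma~\ref{l:step} gives
\[
 \Phi^+(w)=\Bigl[\Phi+\frac\delta\tau\,\frac{(1+\eps(\cdot+\hat\rho))D_{\hat\rho}\Phi}{1+\eps\Phi_{\hat\rho}/\tau}
 -(1+\eps\,\cdot)\,\kappa\,\frac{D_{\hat\rho}X}{1+X_{\hat\rho}}\Bigr]\Bigl(w-\frac\delta\tau(1+\eps w)\Bigr).
\]
Particles never move to the right, and $\delta/\tau$ is small, so $d_1$ is still positive after the step. Under \eqref{stop}, the terms of first order in $\delta/\tau$ cancel. By \eqref{small}, the noiseless part of $\Phi^+-\Phi$ is thus
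\[
 O\bigl(\delta(\delta+\rho+\eps)/\tau^2\bigr)=O\bigl(1/(\zeta\tau^2)\bigr)
\]
on a fixed disc.

On that disc $\kappa$ is bounded and $\Theta(\tau w)=(w-\Phi/\tau)/(1+\eps\Phi/\tau)=w+O(1/\tau)$. By \eqref{cov}, the covariance of $X$ is the constant $\vartheta/(\zeta\tau)$ plus a holomorphic error $O(1/(\zeta\tau^2))$. Hence $\E\|X'\|^2\le C/(\zeta\tau^2)$. Now write
\[
 \frac{D_{\hat\rho}X}{1+X_{\hat\rho}}=D_{\hat\rho}X-\frac{X_{\hat\rho}D_{\hat\rho}X}{1+X_{\hat\rho}} .
\]
The first term gives a martingale increment of variance $O(1/(\zeta\tau^2))$. By \eqref{mom}, $\|X\|\le1/2$ except with probability $C/(\zeta\tau^2)$. On that event the second term is at most $2\|X\|\|X'\|$, whose mean is $O(1/(\zeta\tau^{3/2}))$. Cauchy's estimates transfer these bounds to $\alpha_0,\dots,\alpha_3$.

\emph{Summation.} Stop when \eqref{stop} first fails, and sum over $\tau\ge L$ in steps of $1/\zeta$. Outside an event of probability $C/L$, the maximal displacement of $(\alpha_0,\dots,\alpha_3)$ is bounded by a random variable of mean $CL^{-1/2}$. We conclude as for DBM. For bounded $\tau$ we have $\Psi=H+O(\eps)$ on the disc, so $A_k(\tau)=\alpha_k+o(1)$.
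\end{proof}

\section{Convergence to $\ALE$}\label{s:conv}

In Sections~\ref{s:sde}--\ref{s:id} we assume $\cL\to0$, so that Lemma~\ref{l:base} applies. For the discrete models we extend $Y_t$ as a step function of $t$.

\subsection{Evolution of the rescaled Stieltjes transform}\label{s:sde}

\begin{proposition}\label{p:sde}
Fix $\sT,B>0$. Up to time $\sT$, or the first time $t\ge-\sT$ with $|Y_t(\ri)|>B$ if that is earlier,
\[
 Y_t-Y_{-\sT}=M_t+\int_{-\sT}^t(Y_rY_r'+c_\beta Y_r'')\,dr+o_{\mathbb P}(1).
\]
The error is uniform in $t$ and locally uniform on $\mathbb H$. Here $M$ is a martingale with predictable covariation $\int\mathcal Q_{Y_r}(w,w')\,dr+o(1)$. The expected sum of the fourth powers of its jumps tends to zero.
\end{proposition}

\begin{proof}
Before the stop, $Y$ and its derivatives are bounded on compact subsets of $\mathbb H$.

\emph{DBM.} Let $z=z_s+\chi w$ and take $f=(z-x)^{-1}$ in \eqref{MV} and \eqref{ito}. Expand $b(x)$ at the real point $z_s$, and use $\ddot z_s=F_s(z_s)$. This gives the stated equation, with bracket exactly $\mathcal Q_Y$ and the additional drift
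\[
 -\zeta b'(z_s)(Y+wY')-n\chi\zeta\Bigl[(F_s^n-F_s)(z_s)+\int\Bigl(\frac{(x-z_s)^2}{(z-x)^2}-1\Bigr)b[z_s,z_s,x]\,\mu_s^n(dx)\Bigr].
\]
The first term is $O(\zeta)$. The term with $F^n-F$ has expectation $O(\chi\zeta)$, by Proposition~\ref{p:global}. The last integrand is $O(\chi/|z-x|)$, and
\[
 \int|z-x|^{-2}\,d\mu_s^n=\frac{\Im Y}{\zeta\,\Im w}.
\]
By Cauchy--Schwarz, the last term contributes $O(\zeta^{3/2})$. All three tend to zero.

\emph{Discrete models.} By \eqref{small}, the noiseless part of the increment in \eqref{Ystep} is
\[
 \zeta^{-1}YY'+\tfrac12\delta(\rho-\delta)Y''+O(\eps/\zeta).
\]
Also $\kappa=\kappa_0+O(\eps)$, where $\kappa_0=-1$ for corners and $\kappa_0=1/\theta$ for walks.

Let $M$ be the sum of the increments $(\kappa D_\rho X)(w-\delta)$. In both models $\kappa_0^2\vartheta=2/\beta$. So \eqref{cov} gives the covariation, and \eqref{mom} with $\tau=1$ gives the bound on the jumps.

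By \eqref{mom}, with probability $1-O(\eps)$ we have $\|X\|\le1/2$ at all $O(\zeta)$ steps. The rest of the noise is then $-\kappa_0XX'+O(\eps\|X\|^2+\|X\|^3)$. The error has mean $O(\eps^{1/2}/\zeta)$. The sum of the terms $XX'$ differs from the sum of their conditional means by $O(\eps^{1/2})$ in $L^2$. By \eqref{cov}, each conditional mean is $\vartheta Y''/(2\zeta)+O(\eps/\zeta)$.

The coefficient of $Y''/\zeta$ is therefore $\frac12(\zeta\delta(\rho-\delta)-\kappa_0\vartheta)$. This equals $\frac12(-1+1/\theta)$ for corners and $\frac12(1/\theta-1)$ for walks. Both equal $c_\beta$.
\end{proof}

\subsection{Tightness of the rescaled transforms}

Apply Proposition~\ref{p:cons} at the time $T^\circ$ of Lemma~\ref{l:base}, with $2p=\sT+L+1$ and $L'=L+2\sT+2$. Since $L$ may be taken large, \eqref{shear} shows that
\begin{equation}\label{tight}
 \sup_{|t|\le\sT}\bigl(|Y_t(\ri)|+x_1(t)_+\bigr)\quad\text{is tight}.
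\end{equation}
With Proposition~\ref{p:sde}, this makes the processes $Y$ tight, with continuous limits \cite[Chapter VI]{JS}. Let $Y^\infty$ be a subsequential limit. By (P), it is particle-generated at all times.

The stopped martingales in Proposition~\ref{p:sde} have bounded fourth moments. For all but countably many $B$, the stopping time is almost surely a continuous functional at the limit. Hence the martingale and bracket identities pass to the limit \cite[Chapter IX]{JS}. Put
\[
 \widehat Y_t(w)=Y^\infty_t(w-t^2/4)-t/2 .
\]
Then $\widehat Y$ satisfies condition (ii) of Theorem~\ref{t:HZ}, so far with $M$ a local martingale.

Given $t\in\R$ and $\tau\ge C$, use Proposition~\ref{p:cons} again, now at $T^\circ$ with $2p=t+\tau$. Here $\Lambda_n\to0$, and the conclusion is a closed condition, so it passes to the limit. In \eqref{taylor} we have $|w+d_j|\ge d_j/2$ when $\Im w\ge|w|/2$. By \eqref{shear} we obtain the following statement.
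\begin{itemize}
\item[(E)] For all $t\in\R$ and $\tau\ge C$, with probability at least $1-C\tau^{-1/4}$, the function $\widehat Y_t$ has no pole in $[\tau^2/4,\infty)$, and
\[
 \Bigl|\widehat Y_t\Bigl(\frac{\tau^2}4+\tau w\Bigr)-\frac\tau2-w+\frac{w^2}\tau\Bigr|\le C\tau^{-5/4}(1+|w|^3)\qquad\text{for }\Im w\ge\frac{|w|}2 .
\]
\end{itemize}

\subsection{Identification of the limit}\label{s:id}

\begin{proposition}\label{p:id}
The process $\widehat Y$ satisfies the hypotheses of Theorem~\ref{t:HZ}, with $\mathfrak d=1/2$.
\end{proposition}

\begin{proof}
Property (E) and the equation are invariant under time shifts. So it suffices to estimate $\widehat Y_0$, with uniform constants. For large $N$ let
\[
 \mathcal D_N=\{w:\ \Re w\le0,\ \Im w\ge1,\ N^2\le|w|\le4N^2\}.
\]
We first show that, with probability at least $1-CN^{-10}$,
\begin{equation}\label{ll}
 |\widehat Y_0(w)-\sqrt w|\le CN^{1/2}/\Im w\qquad\text{for all }w\in\mathcal D_N .
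\end{equation}

Put $\tau=N^{40}$ and work on the event (E) at time $-\tau$. Let $q^2\in\mathcal D_N$ with $y=\Im q\asymp N$. For $-\tau\le t\le0$ set
\[
 w_t=(q-t/2)^2,\qquad\eta_t=\Im w_t,\qquad D_t=\eta_t\bigl(\widehat Y_t(w_t)-\sqrt{w_t}\bigr).
\]
Then $\dot\eta=-y$ and $\eta_0\ge1$. Property (E) with $w=q+q^2/\tau$ gives $|D_{-\tau}|\le CN^4\tau^{-1/4}\le1$. The equation for $\widehat Y$ gives
\[
 dD=\eta\,dM+\bigl[(\widehat Y'-y/\eta)D+c_\beta\eta\widehat Y''\bigr]dt .
\]

Stop when $|D|^2=N$. Until then $\Im\widehat Y\le y+|D|/\eta\le2y$. By \eqref{nev}, $\Re\widehat Y'-y/\eta\le|D|/\eta^2$. So the drift of $|D|^2$ is at most
\[
 2|D|^3/\eta^2+C(1+|D|)\,y/\eta ,
\]
and its bracket has rate at most $C|D|^2y/\eta$. We have $\int\eta^{-2}dt\le1/y$ and $\int(y/\eta)\,dt\le C\log N$. The total drift is therefore $O(N^{1/2}\log N)$, and the total bracket is $O(N\log N)$. By the exponential martingale inequality, the stop is reached with probability at most $\exp(-cN/\log N)$.

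Take a union bound over an $N^{-3}$-net of $\mathcal D_N$. Near the net points $|\widehat Y_0'|\le CN$, by \eqref{nev} and Harnack's inequality. This proves \eqref{ll}.

Now fix a large $N_0$. With probability at least $1-CN_0^{-1/4}$, the bound \eqref{ll} holds for all $N=2^kN_0$, $k\ge0$, and by (E) all poles of $\widehat Y_0$ are at most $N_0^2/4$. On this event consider the domain $\{\Re w>0,\ |w|>N_0^2\}$. The Nevanlinna representation gives $|\widehat Y_0(w)|\le C(N_0)|w|$ there. The function $w^{3/4}(\widehat Y_0(w)-\sqrt w)$ is holomorphic in this domain, and by \eqref{ll} it is bounded by $C(N_0)$ on the boundary. By the Phragm\'en--Lindel\"of principle the same bound holds inside.

For $w\in\mathbb H$ we have $|w|^{-3/4}\le2(\Im\sqrt w)^{1/2}/\Im w$. On $\mathcal D_N$ we have $\Im\sqrt w\asymp N$. So the bound in Theorem~\ref{t:HZ}(i) holds with $\mathfrak d=1/2$ and a constant depending only on $N_0$. Letting $N_0\to\infty$ shows that the constants are tight.

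Finally, \eqref{ll} gives $\Im\widehat Y_t(\ri)\le N^2\Im\widehat Y_t(\ri N^2)\le CN^3$ with probability at least $1-CN^{-10}$. Thus $\sup_t\E\Im\widehat Y_t(\ri)<\infty$. By \eqref{nev} and Harnack's inequality the brackets are integrable, so $M$ is a true martingale.
\end{proof}

\begin{proof}[Proof of \textup{(a)}$\Rightarrow$\textup{(b)} in Theorem~\ref{t:main}]
By Theorem~\ref{t:HZ}, the poles of $Y_t^\infty$ are $\mathcal A_i^\beta(t)-t^2/4$. Take a Skorokhod representation of the convergent subsequence that includes the variables \eqref{tight}. Let $t_n\to t$ be rescaled model times. By (P), $\sum_j\delta_{x_j(t_n)}$ converges vaguely to the measure of $Y_t^\infty$. The particles have a common upper bound, so $x_i(t_n)\to\mathcal A_i^\beta(t)-t^2/4$ for every $i$. The limit is continuous in $t$, so the convergence is locally uniform.

Lemma~\ref{l:base} gives $(\lambda_i(s)-E_s)/\chi=x_i(t)+t^2/4+o(1)$, together with $T/\zeta\to\infty$ and $\eps\to0$. All subsequential limits have the same law, which proves (b).
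\end{proof}

\subsection{Necessity of the criterion}

\begin{proof}[Completion of the proof of Theorem~\ref{t:main}]
Clearly (b) implies (c). Assume (c), and suppose that $\cL\not\to0$. Proposition~\ref{p:cons} applies, and along a subsequence $\Lambda_n\ge\Lambda>0$. Fix an integer $k>2(1+4/\Lambda)^3$. Let $\tau$ be large, and let $-\tau_n\to-\tau$ be rescaled model times with $\tau_n\in[\tau,\tau+1]$.

We claim that for large $n$, on the event of Proposition~\ref{p:cons} with $L=\tau$ and $L'=\tau+1$,
\[
 x_1(-\tau_n)-x_k(-\tau_n)\ge\tau .
\]
Otherwise there is a sequence of realizations violating this, along which $Y_{-\tau_n}$ converges. By (P) the limit is particle-generated. By \eqref{taylor}, its poles $-\tau d_j$ satisfy $\sum d_j^{-3}\le2$ and $\sum d_j^{-4}\ge\Lambda/2$. Hence $d_1\le4/\Lambda$. But also $d_k\le d_1+1$, so $\sum d_j^{-3}\ge k(1+4/\Lambda)^{-3}>2$. This contradiction proves the claim.

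Gaps do not depend on the centering, and $\ALE$ is stationary. So (c) gives
\[
 \mathbb P\bigl(\mathcal A_1^\beta(0)-\mathcal A_k^\beta(0)\ge\tau\bigr)\ge1-C\tau^{-1/4}
\]
for all large $\tau$, which is impossible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
(i) Let $u^\infty$ and $z^\infty_s$ be the threshold and the characteristics for $\mu^\infty$. Suppose $u^\infty=E_0^\infty$. By the first bound in \eqref{dist}, the backward solutions then converge to $E_s^\infty$ at every time $s$ as $y\downarrow E_T^\infty$. The second bound in \eqref{dist} contradicts the hypothesis. So $u^\infty>E_0^\infty$. By Lemma~\ref{l:edge}(ii), $\partial_xz_T^\infty(x)<0$ at some $x\in(E_0^\infty,u^\infty)$.

The proof of Proposition~\ref{p:global}, without the terms \eqref{ito}, gives $\|\mu_s-\mu_s^\infty\|\le C\|\mu_0-\mu_0^\infty\|\to0$. So the forces converge in $C^1$, uniformly in time. Also $v_0\to v_0^\infty$ in $C^1$ near $x$. Hence $\partial_xz_T(x)<0$ for large $n$, which forces $u>x$. Thus $u-a_1$ is bounded below, and $\cL=O(1/n)$.

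(ii) Let $d=u-a_1$. By \eqref{dist}, $|g_0'(u)|\le C/T$. For $\max(d,\eta)\le x\le\mathfrak b$, the mass condition gives $|g_0'(u)|\ge\mathfrak b/(4\sqrt x)$. Since $T\ge C\sqrt\eta$ with $C$ large, we get $d>\eta$, and then $d\ge cT^2$. Therefore
\[
 \cL\le\frac8{n\,\mu_0([a_1-d,a_1])}\le\frac C{nT^3}\to0 .
\]

For the last assertion, these data satisfy the mass condition with $\eta=0$ and $\mathfrak b=1/2$, so (ii) gives sufficiency. Conversely, write $u-a_1=n^{-2/3}d$. Then
\[
 n^{1/3}T\sum_j(d+j^{2/3}-1)^{-2}=1 .
\]
If $n^{1/3}T$ is bounded along a subsequence, so is $d$. Then $\cL^{-1}=\sum_jd^3(d+j^{2/3}-1)^{-3}$ is bounded as well, and Theorem~\ref{t:main} excludes convergence.
\end{proof}

\end{document}
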